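\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Tr}{\mathsf{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\step}[1]{\smallskip\noindent\textit{#1}}
\allowdisplaybreaks

\begin{document}

\title[Mean curvature flow with junctions of any order]{Multiphase mean curvature flow with junctions of any order: Weak-strong uniqueness and existence of strong solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

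\begin{abstract}
We prove that in every dimension, and for all admissible surface tensions, BV and varifold-BV solutions to multiphase mean curvature flow are unique as long as they remain regular clusters with continuous energy. A regular cluster may contain triple lines, quadruple points, and simplicial junctions of any higher order, and it need only be of class $C^{1,\alpha}$. Such a principle was known for planar networks and for triple line clusters in $\R^3$, both of class $C^5$. We also construct a strong solution starting from any regular cluster, so that uniqueness for short times is unconditional. The main tools are gradient flow calibrations with singular weights and a Hardy inequality for partitions.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Weak solutions to multiphase mean curvature flow are designed to pass through topology changes. A first test for such a concept is whether it agrees with the classical evolution before any topology change has occurred. Fischer, Hensel, Laux, and Simon \cite{FHLS} showed that BV solutions pass this test in the plane. In three dimensions, a typical cluster contains points at which four phases meet. For such clusters the question was left open in \cite{FHLS} and again by Hensel and Laux \cite{HL}, who point out that even the short-time existence of a classical evolution was unknown.

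We settle both questions in every dimension. From any $C^{1,\alpha}$ cluster whose junctions are simplicial and satisfy the angle condition, a strong solution exists for a short time. If the surface tensions exclude nucleation, then every weak solution agrees with it and depends on the initial data in a quantitative way. No curvature bound and no higher-order compatibility condition is imposed on the initial cluster.

\subsection{Multiphase mean curvature flow}
Let $d,P\geq2$, and fix surface tensions $\sigma_{ij}=\sigma_{ji}>0$ for $i\neq j$. For a partition $\chi=(\chi_1,\dots,\chi_P)$ of $\R^d$, let $I_{ij}$ be the common reduced boundary of the phases $i$ and $j$, and let $n_{ij}$ be its unit normal pointing into phase $j$. Multiphase mean curvature flow is the gradient flow of
\[
E[\chi]=\sum_{i<j}\sigma_{ij}\mathcal H^{d-1}(I_{ij}).
\]
Each interface moves by its mean curvature, and wherever three phases meet, Herring's condition holds:
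\begin{equation}\label{herring}
\sigma_{ij}n_{ij}+\sigma_{jk}n_{jk}+\sigma_{ki}n_{ki}=0.
\end{equation}

Classical solutions exist for short times for planar networks \cite{BR,GMP,MNPS}. In higher dimensions they are known for clusters whose only junctions are triple edges \cite{DGK,Freire,SW}; see \cite{ST2} for the regularity of Brakke flows near such edges. BV solutions arise, under an assumption of energy convergence, as limits of the thresholding scheme \cite{LO}. For equal surface tensions, varifold-BV solutions exist for all times \cite{KT,ST1}.

\subsection{The uniqueness properties of weak solutions}
The planar theorem of \cite{FHLS} was extended to triple line clusters in $\R^3$ in \cite{HL}, and past the disappearance of a circular grain in the plane in \cite{FHMM}. Table~\ref{tab} compares the closest results with ours.

\begin{table}[h]
\begin{tabular}{llll}
&\emph{Dimension}&\emph{Junctions}&\emph{Initial cluster}\\[1mm]
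\cite{FHLS}&$d=2$&triple points&$C^5$, compatible to third order\\
\cite{HL}&$d=3$&triple lines&$C^5$, compatible to third order\\
Theorem~\ref{main}&$d\geq2$&simplicial, any order&$C^{1,\alpha}$, condition \eqref{herring}\\[2mm]
\end{tabular}
\caption{Weak-strong uniqueness in the presence of junctions.}\label{tab}
\end{table}

We do not treat non-simplicial junctions or initial data violating \eqref{herring}. Nor do we go beyond a topology change, after which uniqueness fails in general \cite{FHLS}.

\subsection{Calibrations near a quadruple point}
The method of \cite{FHLS} rests on gradient flow calibrations, a time-dependent version of the paired calibrations of Lawlor and Morgan \cite{LM}. These are Lipschitz vector fields whose differences extend the normals of the strong solution, so they can exist only if the curvature is bounded.

This should not be expected at a quadruple point. For equal surface tensions, the model cone consists of six planar sectors of opening $\theta=\arccos(-1/3)$. In polar coordinates on the sectors, the normal displacements
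\[
u_{ij}=c_{ij}\,r^{\pi/\theta}\cos(\pi\varphi/\theta)
\]
are harmonic and have zero conormal derivative. They solve the linearized problem as soon as they add up to zero on each of the four edges, which imposes four linear conditions on six coefficients. Since $\pi/\theta\approx1.64$, their second derivatives are unbounded. We therefore allow the curvature to blow up where four or more phases meet, and also at the initial time.

\section{Main results}

\subsection{Weak-strong uniqueness principle}
The notions in the following statements are defined in Section~\ref{sec:def}. Our weak solutions include the BV and varifold-BV solutions of \cite{FHLS}. All junctions are admissible for the surface tensions allowed there, in particular for equal surface tensions.

\begin{theorem}[Existence, weak-strong uniqueness, and stability]\label{main}
Let $d,P\geq2$, and let $\bar\chi_0$ be a regular cluster in $\R^d$ with admissible junctions. Then a strong solution with initial datum $\bar\chi_0$ exists on some time interval.

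Moreover, let $\bar\chi$ be any strong solution with this datum, defined on $[0,T]$ and with exponent $\alpha$. Let $\chi$ be a weak solution on $[0,T]$ with initial partition $\chi_0$ and initial energy $e_0$.
\begin{itemize}
\item[i)] If $\chi_0=\bar\chi_0$ and $e_0=E[\bar\chi_0]$, then $\chi(t)=\bar\chi(t)$ and $e(t)=E[\bar\chi(t)]$ for all $t\in[0,T]$. For a.e.\ $t$, the varifold of the weak solution is that of $\bar\chi(t)$.
\item[ii)] If $\varepsilon:=(e_0-E[\bar\chi_0])_++\|\chi_0-\bar\chi_0\|_{L^1}^{\alpha/2}\leq1$, then
\[
\sup_{t\in[0,T]}\sum_i\int\chi_i(x,t)\min\{\dist(x,\bar\Omega_i(t)),1\}\,dx\leq C\varepsilon,
\]
where $C$ does not depend on the weak solution.
\end{itemize}
\end{theorem}

\begin{proof}
Existence is Theorem~\ref{thm:exist}. Theorem~\ref{thm:calib} provides a weighted calibration for $\bar\chi$, and Proposition~\ref{prop:stab} then yields i) and ii).
\end{proof}

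Since the flow can be restarted from any regular cluster, uniqueness requires no a priori information on velocity or curvature.

\begin{corollary}\label{cor}
Let $\bar\chi$ be a weak solution on $[0,T]$ with $e_0=E[\bar\chi(0)]$. Suppose that for each $t<T$ the partition $\bar\chi(t)$ is a regular cluster with admissible junctions, and that $t\mapsto E[\bar\chi(t)]$ is continuous on $[0,T)$. Then every weak solution $\chi$ with the same initial data equals $\bar\chi$ on $[0,T]$.
\end{corollary}

\begin{proof}
Let $e,\bar e$ be the functions in \eqref{edi} for the two solutions. Let $t_1$ be the supremum of all $t<T$ such that $\chi=\bar\chi$ and $e=\bar e=E[\bar\chi]$ on $[0,t]$. If $t_1<T$, these identities hold at $t_1$ by continuity. From time $t_1$ on, both flows are then weak solutions with data $(\bar\chi(t_1),E[\bar\chi(t_1)])$. By Theorem~\ref{main} the identities persist beyond $t_1$, a contradiction.
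\end{proof}

By Remark~\ref{rem:local}, this corollary contains the uniqueness assertions of \cite{FHLS} and \cite{HL}.

\subsection{Basic definitions}\label{sec:def}
A \emph{reference partition} is given by a map $\lambda\in C^\infty(\R^d;\R^P)$, constant outside a ball, with the following property. Writing
\[
\delta_i=\lambda_i-\min_k\lambda_k,\qquad J(y)=\{i:\delta_i(y)=0\},
\]
the gradients $\nabla\lambda_i(y)$, $i\in J(y)$, are affinely independent at every $y$. The $i$-th phase is $\{y:J(y)=\{i\}\}$. For a set $K$ of indices, put $\Gamma_K=\{y:K\subset J(y)\}$. We call the sets $\Gamma_{ij}$ \emph{faces} and the sets $\Gamma_{ijk}$ \emph{edges}, and we set
\[
\Gamma=\bigcup_{i\neq j}\Gamma_{ij},\qquad\Sigma=\bigcup_{|K|=4}\Gamma_K,\qquad d_\Sigma=\min\{\dist(\cdot,\Sigma),1\}.
\]

Near any point $y_0$, and for fixed $k\in J=J(y_0)$, the functions $\lambda_i-\lambda_k$ with $i\in J\setminus\{k\}$ are part of a coordinate system, while $\delta_i\geq c>0$ for $i\notin J$. We call this a \emph{flat chart}. Lowering the values $\lambda_i$, $i\in K$, to the minimum in such charts, we find $c_0>0$ such that
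\begin{equation}\label{geom}
\dist(y,\Gamma_K)\leq C\sum_{i\in K}\delta_i(y)\qquad\text{whenever }\sum_{i\in K}\delta_i(y)\leq c_0.
\end{equation}

For a $C^1$ diffeomorphism $\psi$ of $\R^d$, define
\begin{equation}\label{pna}
p_i=(\nabla\psi)^{-\Tr}\nabla\lambda_i,\quad p_{ij}=p_i-p_j,\quad\bar n_{ij}=\frac{p_{ij}}{|p_{ij}|},\quad a_{ij}=\frac{\sigma_{ij}}{|p_{ij}|}.
\end{equation}
Near $\Gamma_{ij}$ we have $p_{ij}\neq0$, and $\bar n_{ij}$ is the normal of $\psi(\Gamma_{ij})$. Where $p_{ij}=0$, we set $\bar n_{ij}=0$.

\begin{definition}[Regular clusters]
A \emph{regular cluster} is the image of a reference partition under a diffeomorphism $\psi$ of class $C^{1,\alpha_0}$, for some $\alpha_0\in(0,1)$, such that $\psi$ is the identity outside a ball and the normals $\bar n_{ij}$ satisfy \eqref{herring} on all edges.

It has \emph{admissible junctions} if for every $y$ there are $q_1,\dots,q_P\in\R^d$ with $|q_i-q_j|=\sigma_{ij}$ for distinct $i,j\in J(y)$, and $|q_i-q_j|<\sigma_{ij}$ for all other pairs $i\neq j$.
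\end{definition}

Up to a factor, $p_{ij}+p_{jk}+p_{ki}=0$ is the only linear relation among these three vectors on $\Gamma_{ijk}$. Hence \eqref{herring} is equivalent to
\begin{equation}\label{herring2}
a_{ij}=a_{jk}=a_{ki}\qquad\text{on }\Gamma_{ijk}.
\end{equation}
In that case the $a_{ij}$ define a single function $a$ on $\Gamma$. By \eqref{geom}, two nearby points on different faces lie within a comparable distance of the intersection of these faces. So a function on $\Gamma$ that is H\"older continuous on each face is H\"older continuous on $\Gamma$.

In \cite{FHLS} it is assumed that the $\sigma_{ij}$ are the edge lengths of a non-degenerate simplex with $P$ vertices. Projecting this simplex onto the affine hull of the vertices in $J(y)$ strictly shortens all other edges. Thus all junctions are admissible under that assumption.

\begin{remark}\label{rem:local}
Regularity is a local property. Suppose that a partition has bounded interfaces, and that it is described near each point as above by $C^{1,\alpha_0}$ functions $\phi_i$ in place of the $\lambda_i$. At a given point, the simplices spanned by the relevant gradients in two such descriptions are positively homothetic. A partition of unity therefore gives a global description $\phi$. Let $\lambda$ be a smooth map that is $C^1$-close to $\phi$, and pass from $\phi$ to $\lambda$ by finitely many small changes, each supported in one chart. The differences $\phi_i-\phi_k$ are coordinates there, so each change moves the partition by a $C^{1,\alpha_0}$ diffeomorphism.

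Three hypersurfaces meeting along a common boundary at angles in $(0,\pi)$ admit such a local description. They can be written as parts of $\{s_1=0\}$, $\{s_2=0\}$, and $\{s_2=g(s_1,z)\}$, and then $(g,s_2,z)$ are flat coordinates. Hence the clusters of \cite{FHLS,HL} are regular.
\end{remark}

\begin{definition}[Strong solutions]\label{def:strong}
Let $\psi_t$, $t\in[0,T]$, be $C^1$ diffeomorphisms equal to the identity outside a fixed ball, with $\psi$ and $\nabla\psi$ continuous on $\R^d\times[0,T]$. Let $\bar\chi(t)$, with phases $\bar\Omega_i(t)$, be the image of a reference partition under $\psi_t$. For $\tau\geq0$ put
\[
\ell=\sqrt{t+\tau},\qquad\rho=\min\{d_\Sigma,\ell\},\qquad B=(\partial_t\psi_t)\circ\psi_t^{-1}.
\]
We call $\bar\chi$ a \emph{strong solution} with exponent $\alpha\in(0,1)$ if the following holds for some $\tau\geq0$ and all $t>0$.
\begin{itemize}
\item[i)] The derivatives below are continuous, those in \eqref{reg2} away from $\Sigma$, and
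\begin{align}
|\partial_t^j\nabla^k\psi|&\leq C\ell^{1+\alpha-k-2j}&&(j=1,2,\ k=0,1),\label{reg1}\\
|\partial_t^j\nabla^k\psi|&\leq C\ell^{-2j}\rho^{1+\alpha-k}&&(j=0,1,\ k=2,3).\label{reg2}
\end{align}
\item[ii)] Condition \eqref{herring} holds on all edges, and $B\cdot\bar n_{ij}=-\nabla^{\mathrm{tan}}\cdot\bar n_{ij}$ on $\psi_t(\Gamma_{ij}\setminus\Sigma)$.
\end{itemize}
\end{definition}

The choice $\tau=0$ gives the largest class. If $\psi$ is smooth up to $t=0$, any $\tau$ may be used.

\begin{definition}[Weak solutions]
A \emph{weak solution} with initial partition $\chi_0$ and initial energy $e_0<\infty$ consists of partitions $\chi(t)$, velocities $V_{ij}=-V_{ji}$ on $I_{ij}(t)$, and $(d-1)$-varifolds $\cV_t$ with weight measures $\mu_t$, all measurable in $t$, such that:
\begin{itemize}
\item[i)] $\partial_t\chi_i=\sum_{j\neq i}V_{ij}\,\mathcal H^{d-1}\llcorner I_{ij}$ in distributions, with $\chi(0)=\chi_0$.
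\item[ii)] For a.e.\ $t$, the varifold $\cV_t$ is the sum of the interfaces $I_{ij}$, $i<j$, with densities $\sigma_{ij}$, and of a further varifold $\cV_t'$. Its first variation is $\delta\cV_t(X)=-\int H\cdot X\,d\mu_t$, where $H$ is parallel to $n_{ij}$ a.e.\ on $I_{ij}$.
\item[iii)] For a.e.\ $t$,
\begin{equation}\label{edi}
\mu_t(\R^d)\leq e(t):=e_0-\frac12\int_0^t\Big(\sum_{i<j}\sigma_{ij}\int_{I_{ij}}V_{ij}^2+\int|H|^2\,d\mu_s\Big)ds.
\end{equation}
\end{itemize}
\end{definition}

BV solutions have $\cV'_t=0$ and $H=V_{ij}n_{ij}$. Varifold-BV solutions have $V_{ij}=H\cdot n_{ij}$, and their mean curvature is normal by Brakke's perpendicularity theorem \cite{Brakke}. The symmetric form of \eqref{edi} is that of De Giorgi's inequality, as in \cite{HL2}.

By i) and iii), $\|\chi(t)-\chi(s)\|_{L^1}\leq Ce_0|t-s|^{1/2}$, and we always use this continuous representative. A strong solution is a BV solution. Indeed, one can integrate by parts on each face after cutting off a neighborhood of $\Sigma$, which has codimension two in $\Gamma$.

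\subsection{Weighted calibrations and the relative entropy inequality}
Given a strong solution, we identify functions of $(y,t)$ and of $(x,t)$ through $x=\psi_t(y)$. Integrals, divergences, and $\nabla B$ refer to $x$. A dot denotes the time derivative at fixed $y$, so $\dot f=\partial_tf+B\cdot\nabla f$, and we put $Df=\ell^2\dot f$. With $\beta=\alpha/2$, define the weights
\[
\omega_i=\delta_i^2(\rho+\delta_i)^{\beta-2},\qquad m_i=\rho^{\beta-2}\min\{\delta_i,\rho\},\qquad\vartheta_i=\ell^{\beta-2}\min\{\delta_i,\ell\},
\]
and $\omega_{ij}=\omega_i+\omega_j$. Where $\rho$ is of order one, $\omega_{ij}$ behaves like the squared distance to $\Gamma_{ij}$, and $m_i$ like the distance to the $i$-th phase.

\begin{definition}[Weighted calibrations]
A \emph{weighted calibration} consists of vector fields $\xi_i,\tilde\xi_i$ supported in a fixed ball. For $t>0$, the fields $\xi_i$, $D\xi_i$, $\tilde\xi_i$ are required to be continuous and bounded, with weak gradients bounded by $C\rho^{\beta-1}$. Put $\xi_{ij}=(\xi_i-\xi_j)/\sigma_{ij}$, define $\tilde\xi_{ij}$ likewise, and let
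\[
Z_{ij}=D\xi_{ij}+\ell^2(\Id-\xi_{ij}\otimes\xi_{ij})(\nabla B)^{\Tr}\xi_{ij},\qquad r_i=\nabla\cdot\xi_i+B\cdot\xi_i.
\]
We require for all $i\neq j$ that
\begin{subequations}
\begin{gather}
|\xi_{ij}-\bar n_{ij}|^2+\big|1-|\xi_{ij}|^2\big|\leq C\omega_{ij},\label{C1}\\
|Z_{ij}|\leq C\ell^\beta\sqrt{\omega_{ij}},\qquad\big|D|\xi_{ij}|^2\big|\leq C\ell^\beta\omega_{ij},\label{C2}\\
|r_i-r_j|+|D(r_i-r_j)|\leq C\ell^\beta m_i\quad\text{in }\bar\Omega_j,\label{C3}\\
|\tilde\xi_{ij}|\leq1-c\,\omega_{ij},\qquad|\tilde\xi_i-\xi_i|\leq C\omega_i,\qquad|\nabla(\tilde\xi_i-\xi_i)|\leq Cm_i.\label{C4}
\end{gather}
\end{subequations}
\end{definition}

For a weak solution with $\chi_0-\bar\chi_0\in L^1$, the interface error and the bulk error are
\[
\cS=\sum_{i<j}\int_{I_{ij}}\big(|n_{ij}-\xi_{ij}|^2+\omega_{ij}\big),\qquad\cM=\sum_i\int\chi_im_i.
\]
With a large constant $K$, the \emph{relative entropy} is
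\begin{equation}\label{entropy}
\cE(t)=e(t)-E[\bar\chi(t)]+\sum_i\int(\chi_i-\bar\chi_i)G_i,\qquad G_i=B\cdot\xi_i+K\vartheta_i.
\end{equation}

\begin{proposition}[Stability of calibrated flows]\label{prop:stab}
Let $\bar\chi$ be a strong solution with a weighted calibration. There are $K,C>0$ such that every weak solution with $\chi_0-\bar\chi_0\in L^1$ satisfies
\begin{gather}
C^{-1}\cE\leq(e-E[\chi])+\cS+\cM\leq C\cE\quad\text{for a.e.\ }t,\label{coerc}\\
\cE(t)\leq C\cE(s)\quad\text{for }0<s\leq t\leq T.\label{gronwall}
\end{gather}
If $\tau>0$, then $s=0$ is allowed. Moreover, assertions i) and ii) of Theorem~\ref{main} hold.
\end{proposition}

\subsection{Existence of calibrations and of strong solutions}

\begin{theorem}\label{thm:calib}
Every strong solution with admissible junctions has a weighted calibration.
\end{theorem}

\begin{theorem}\label{thm:exist}
There is $\alpha_*=\alpha_*(\sigma,d)>0$ with the following property. Let $\bar\chi_0$ be a regular cluster of class $C^{1,\alpha_0}$, and let $0<\alpha<\min\{\alpha_0,\alpha_*\}$. Then, for some $T>0$, there is a strong solution on $[0,T]$ with exponent $\alpha$, with $\tau=0$, and with initial datum $\bar\chi_0$.
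\end{theorem}

\subsection{Structure of the paper}
Section~\ref{sec:outline} explains the main ideas. Proposition~\ref{prop:stab} is proved in Section~\ref{sec:stab} and Theorem~\ref{thm:calib} in Section~\ref{sec:calib}. Sections~\ref{sec:linear} and~\ref{sec:exist}, which contain the proof of Theorem~\ref{thm:exist}, treat the linearized and the nonlinear problem, respectively.

\section{Outline of the strategy}\label{sec:outline}

\subsection{Idea of proof for uniqueness}
The relative entropy of \cite{FHLS} is essentially \eqref{entropy} with $G_i=-\nabla\cdot\xi_i$. Its time derivative contains the square of $r_i-r_j$. Near a quadruple point this square has size $\rho^{2\alpha-4}\delta_i^2$, which is too singular to be controlled. With our choice of $G_i$, the residual $r_i-r_j$ enters only linearly, through a bulk integral with the weight $m_i$.

For a graph $u$ over a face, this bulk integral is comparable to $\int\rho^{\beta-2}u^2$. Since $\Sigma$ has codimension two in the face, Hardy's inequality bounds it by a small multiple of $\int|\nabla u|^2$ and a term of lower order. Lemma~\ref{lem:hardy} extends this inequality to arbitrary partitions. As a result, the calibration needs no expansion at $\Sigma$, and it can be glued together from constructions at faces and edges.

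\subsection{Idea of proof for existence}
We solve for the ambient map $\psi$ and impose the angle condition in the form \eqref{herring2}. The boundary data of the linearized problem are then differences of functions attached to the faces. Such data are automatically compatible at higher-order junctions, because a quadratic form can be prescribed freely on the edges of a simplex. Schauder estimates follow once we know that all homogeneous Jacobi fields of degree at most one are affine.

\section{Stability of calibrated flows}\label{sec:stab}

Comparing $\delta_i$ with $\rho$ and with $\ell$, one checks that
\begin{equation}\label{weights}
\omega_i+\sqrt{\omega_i}+|\nabla\omega_i|\leq Cm_i,\quad c\,\delta_i\leq\vartheta_i\leq m_i,\quad\vartheta_i^2\leq C\ell^{\beta-2}\omega_i,\quad\dot\vartheta_i\leq0.
\end{equation}
For continuous, compactly supported vector fields $X_i\in W^{1,1}$, mollification and the Gauss--Green theorem give
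\begin{equation}\label{GG}
\sum_{i<j}\int_{I_{ij}}(X_i-X_j)\cdot n_{ij}=\sum_i\int\chi_i\nabla\cdot X_i.
\end{equation}
Finally, any functions $f_i$ satisfy
\begin{equation}\label{bulk}
\sum_i(\chi_i-\bar\chi_i)f_i=\sum_i\chi_i(f_i-f_j)\quad\text{in }\bar\Omega_j.
\end{equation}

\subsection{A Hardy inequality for partitions}

\begin{lemma}\label{lem:hardy}
For every $\epsilon>0$ there is $C_\epsilon$ such that, for all $t\in(0,T]$ and all partitions $\chi$ of finite energy with $\chi-\bar\chi(t)\in L^1$,
\[
\cM\leq\epsilon\,\cS+C_\epsilon\sum_i\int\chi_i\vartheta_i.
\]
\end{lemma}

\begin{proof}
Put $\gamma=\beta/2$ and $W(s)=d_\Sigma^{\gamma-2}\min\{s,d_\Sigma\}$. At each point, $m_i$ equals either $d_\Sigma^\gamma W(\delta_i)$ or $\vartheta_i$. Hence
\[
m_i\leq r^\gamma W(\delta_i)\mathbf 1_{\{d_\Sigma<r\}}+C_r\vartheta_i\qquad\text{for all }r\in(0,1).
\]
Since $\cM<\infty$ and $\Sigma$ is compact, it suffices to show that each point of $\Sigma$ has a neighborhood $U$ with
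\begin{equation}\label{hardyloc}
\int_U\chi_iW(\delta_i)\leq C(\cS+\cM).
\end{equation}
We work in a flat chart with index set $J$, in which $U$ is compactly contained. Note that $d\geq3$.

\step{Step 1: A vector field with values in a face.}
Suppose first that $i\in J$. Then $\delta_i=\max_{j\in J}(\lambda_i-\lambda_j)$, so in \eqref{hardyloc} we may replace $\delta_i$ by $s=(\lambda_i-\lambda_j)_+$ for a fixed $j\in J\setminus\{i\}$. The face $\Gamma_{ij}$ is a convex cone with nonempty interior in the hyperplane $L=\{\lambda_i=\lambda_j\}$. Let $\varphi$ be a smooth probability density on $L$ with compact support in this interior.

Let $f$ be a Lipschitz function supported in $U$ with $0\leq f\leq W(s)$. As in Bogovski\u{\i}'s formula \cite{Bog}, set
\[
Y(y)=\int_L\varphi(v)\,v\int_0^\infty f(y-\kappa v)\,d\kappa\,dv.
\]
Then $Y$ is Lipschitz, and its divergence in the chart is $f$. It takes values in the cone $\Gamma_{ij}$, on which $\lambda_i$ is minimal. Therefore
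\begin{equation}\label{sign}
Y\cdot\nabla(\lambda_i-\lambda_k)\leq0\qquad\text{for all }k\in J.
\end{equation}

\step{Step 2: The size of $Y$.}
In the chart, $\Sigma$ lies in finitely many subspaces of codimension three. Hence the part of a $(d-1)$-dimensional disc of radius $R$ within distance $r$ of $\Sigma$ has measure at most $Cr^2R^{d-3}$. For $0<q<2$, the mean of $\dist(\cdot,\Sigma)^{-q}$ over such a disc centered at $y$ is thus at most $C(d_\Sigma(y)+R)^{-q}$. As $s$ is constant on $y+L$,
\begin{align*}
|Y(y)|&\leq C\int_L|v|^{2-d}f(y-v)\,dv\leq C\int_0^\infty R^{1-d}\int_{L\cap B_R}f(y-v)\,dv\,dR\\
&\leq C\int_{d_\Sigma(y)}^\infty R^{\gamma-2}\min\{s,R\}\,dR\leq Cs\,(d_\Sigma+s)^{\gamma-1}\leq C\sqrt{\omega_i}.
\end{align*}
The last step uses $s\leq\delta_i$ and $\rho\leq d_\Sigma$.

\step{Step 3: Conclusion.}
Let $\theta\geq0$ be a cutoff function in the chart with $\theta=1$ on $U$. Let $X$ be the Piola transform of $\theta Y$ to the variable $x$. By \eqref{GG},
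\[
\int\chi_if\leq C\sum_{k\neq i}\int_{I_{ik}}(X\cdot n_{ik})_++C\int\chi_i|\nabla\theta||Y|.
\]
The last integral is at most $C\cM$ by \eqref{weights}. For $k\in J$, \eqref{sign} says that $X\cdot\bar n_{ik}\leq0$. Using \eqref{C1}, we obtain
\[
X\cdot n_{ik}\leq C\sqrt{\omega_i}\,|n_{ik}-\bar n_{ik}|\leq C\big(|n_{ik}-\xi_{ik}|^2+\omega_{ik}\big).
\]
For $k\notin J$ we simply have $|X|\leq C\leq C\omega_{ik}$ in the chart. Taking the supremum over $f$ proves \eqref{hardyloc}.

If $i\notin J$, we repeat the argument with $s=1$ and any face. Now $\omega_i\geq c$ and $m_i\geq c$ in the chart, so only the bound $|Y|\leq C$ is needed.
\end{proof}

\subsection{Relative entropy inequality: Proof of Proposition~\ref{prop:stab}}

\step{Step 1: Coercivity.}
By \eqref{C1} and \eqref{C4}, $\tilde\xi_{ij}=\xi_{ij}=\bar n_{ij}$ on $\Gamma_{ij}$. Applying \eqref{GG} to both $\chi$ and $\bar\chi$ gives
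\begin{align*}
\cE={}&e-E[\chi]+\sum_{i<j}\sigma_{ij}\int_{I_{ij}}(1-\tilde\xi_{ij}\cdot n_{ij})\\
&+\sum_i\int(\chi_i-\bar\chi_i)\big(r_i+\nabla\cdot(\tilde\xi_i-\xi_i)\big)+K\sum_i\int\chi_i\vartheta_i.
\end{align*}
We have $2(1-\tilde\xi_{ij}\cdot n_{ij})=|n_{ij}-\tilde\xi_{ij}|^2+1-|\tilde\xi_{ij}|^2$. So by \eqref{C1} and \eqref{C4}, the surface term lies between $c\,\cS$ and $C\cS$. The next term is at most $C\cM$ in absolute value, by \eqref{bulk}, \eqref{C3}, and \eqref{C4}. Apply Lemma~\ref{lem:hardy} with $\epsilon$ small, and then choose $K$ large. This proves \eqref{coerc}.

\step{Step 2: The time derivative.}
For $t>0$, the functions $G_i$ are continuous and locally of class $W^{1,1}$ in space and time. They are bounded in $x$ and independent of $x$ outside a ball. By approximation, they may be used as test functions in the equation for $\chi_i-\bar\chi_i$. Thus $\cE$ is locally absolutely continuous on $(0,T]$. With $G_{ij}=(G_i-G_j)/\sigma_{ij}$,
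\[
\frac{d}{dt}\sum_i\int(\chi_i-\bar\chi_i)G_i=\sum_{i<j}\sigma_{ij}\int_{I_{ij}}(V_{ij}-B\cdot n_{ij})G_{ij}+\sum_i\int(\chi_i-\bar\chi_i)(\dot G_i+G_i\nabla\cdot B).
\]
Let $A=\nabla B$, and write $\delta E[\chi]=\sum_{i<j}\sigma_{ij}\int_{I_{ij}}(\nabla\cdot B-n_{ij}\cdot An_{ij})$. Then $\frac d{dt}E[\bar\chi]=\delta E[\bar\chi]$. We add the identity $0=\delta\cV_t(B)+\int H\cdot B\,d\mu_t$ to $\cE'$ and complete squares, following \cite{FHLS}. On $I_{ij}$, dropping the indices and using that $H$ is normal,
\begin{multline*}
-\tfrac12V^2-\tfrac12|H|^2+H\cdot B+(V-B\cdot n)G\\
=-\tfrac12(V-G)^2-\tfrac12\big((H-B)\cdot n\big)^2+\tfrac12(G-B\cdot n)^2.
\end{multline*}
By \eqref{reg1}, $|B|^2+|A|\leq C\ell^{\beta-2}$. Together with \eqref{weights}, this gives
\[
(G_{ij}-B\cdot n_{ij})^2\leq C\ell^{\beta-2}\big(|n_{ij}-\xi_{ij}|^2+\omega_{ij}\big).
\]
The varifold $\cV_t'$ has mass at most $e-E[\chi]$. Its contribution per unit mass is at most $\frac12|B|^2+C|A|$. Therefore
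\[
\cE'\leq C\ell^{\beta-2}\big(e-E[\chi]+\cS\big)+\mathcal R,
\]
where
\[
\mathcal R=\delta E[\chi]-\delta E[\bar\chi]+\sum_i\int(\chi_i-\bar\chi_i)(\dot G_i+G_i\nabla\cdot B).
\]

\step{Step 3: The remainder.}
Put $\eta_i=\dot\xi_i+(\nabla\cdot B)\xi_i-A\xi_i$. Differentiating the Piola transform of $\xi_i$ in time shows that
\[
\nabla\cdot\eta_i=(\nabla\cdot\xi_i)^{\boldsymbol\cdot}+(\nabla\cdot\xi_i)\nabla\cdot B.
\]
Insert $G_i=r_i+K\vartheta_i-\nabla\cdot\xi_i$ and apply \eqref{GG} to the fields $\eta_i$. This yields
\[
\mathcal R=\sum_{i<j}\sigma_{ij}\Big(\int_{I_{ij}}Q_{ij}(n_{ij})-\int_{\psi_t(\Gamma_{ij})}Q_{ij}(\bar n_{ij})\Big)+\mathcal R_{\mathrm{bulk}},
\]
with
\[
\mathcal R_{\mathrm{bulk}}=\sum_i\int(\chi_i-\bar\chi_i)\big(\dot r_i+K\dot\vartheta_i+(r_i+K\vartheta_i)\nabla\cdot B\big)
\]
and, again dropping indices,
\begin{align*}
Q(n)&=(1-\xi\cdot n)\nabla\cdot B-n\cdot A(n-\xi)-n\cdot\dot\xi\\
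&=(1-\xi\cdot n)\nabla\cdot B-(n-\xi)\cdot A(n-\xi)-(\xi\cdot A\xi)\,\xi\cdot(n-\xi)\\
&\qquad-\ell^{-2}(n-\xi)\cdot Z-\tfrac12\ell^{-2}D|\xi|^2.
\end{align*}
Both $1-\xi\cdot n$ and $\xi\cdot(n-\xi)$ are linear combinations of $|n-\xi|^2$ and $1-|\xi|^2$. Hence \eqref{C1} and \eqref{C2} give
\[
|Q_{ij}(n)|\leq C\ell^{\beta-2}\big(|n-\xi_{ij}|^2+\omega_{ij}\big).
\]
In particular, $Q_{ij}(\bar n_{ij})=0$ on $\Gamma_{ij}$. Moreover, $\mathcal R_{\mathrm{bulk}}\leq C\ell^{\beta-2}\cM$ by \eqref{bulk}, \eqref{C3}, and \eqref{weights}. In view of \eqref{coerc},
\[
\cE'\leq C\ell^{\beta-2}\cE\leq Ct^{\beta/2-1}\cE.
\]
The coefficient is integrable, so \eqref{gronwall} follows. If $\tau>0$, then $\cE$ extends continuously to $t=0$.

\step{Step 4: The initial time.}
Let $b=\|\chi_0-\bar\chi_0\|_{L^1}$, and assume $\varepsilon\leq1$. Then $\|\chi(s)-\bar\chi(s)\|_{L^1}\leq b+Cs^{1/2}$. We also have $|G_i|\leq Cs^{(\beta-1)/2}$ at time $s$, and $|E[\bar\chi(s)]-E[\bar\chi_0]|\leq Cs^{\alpha/2}$. Hence
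\[
\cE(s)\leq e_0-E[\bar\chi_0]+Cs^{\beta/2}+Cb\,s^{(\beta-1)/2}.
\]
Take $s=b^2$, or let $s\to0$ if $b=0$. Then \eqref{gronwall} gives $\cE(t)\leq C\varepsilon$ for $t>b^2$. By \eqref{geom} and \eqref{weights}, $\cM$ controls the integral in ii). For $t\leq b^2$, that integral is at most $Cb$. This proves ii). If $\varepsilon=0$, then $\cE=0$, and \eqref{coerc} gives i). \qed

\section{Existence of weighted calibrations}\label{sec:calib}

In this section, bounds on $\nabla^k$ refer to the variable $y$. Let $\mathcal F$ be the class of bounded continuous functions $f$ on $\R^d\times[0,T]$ for which $Df$ is continuous when $t>0$ and
\begin{equation}\label{class}
|Df|\leq C\ell^\alpha,\qquad|\nabla^kf|+|\nabla^kDf|\leq C\rho^{\alpha-k}\quad(k=1,2).
\end{equation}
This class contains $\nabla\psi$ and is closed under composition with smooth functions.

\begin{lemma}\label{lem:incr}
Let $f$ be continuous with $|\nabla f|\leq C\rho^{\alpha-1}$. Suppose that either $|f|\leq C\ell^\alpha$, or $|f|\leq C$ and $|Df|\leq C\ell^\alpha$. Then, with $s=|y-y'|$,
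\[
|f(y,t)-f(y',t)|\leq Cs\,(\rho(y,t)+s)^{\alpha-1}.
\]
\end{lemma}

\begin{proof}
If $s\leq\rho/2$, integrate along the segment. Otherwise we must show the bound $Cs^\alpha$. For $s\leq\ell$ it follows from Morrey's lemma, since the mean of $\rho^{\alpha-1}$ over a ball of radius $r\leq2\ell$ is at most $Cr^{\alpha-1}$. For $s>\ell$ it is trivial if $|f|\leq C\ell^\alpha$ or if $s>\ell(T)$. In the remaining case, pass to the time at which $\ell=s$. This changes $f$ by at most $Cs^\alpha$.
\end{proof}

In particular, $a$ and $Da$ are $\alpha$-H\"older continuous on $\Gamma$, uniformly in time.

\subsection{Extension of the normals}
We first consider an edge. In a flat chart, let $f_{ij},f_{jk},f_{ki}$ be functions, antisymmetric in their indices, whose sum vanishes on $\Gamma_{ijk}$. Let $\pi$ be the linear map that replaces the coordinate $\lambda_j-\lambda_k$ by $\lambda_i-\lambda_k$ and keeps the other coordinates. It fixes $\Gamma_{ij}$ and maps $\Gamma_{ik}$ into $\Gamma_{ijk}$. Therefore the functions
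\begin{equation}\label{potentials}
f_k=0,\qquad f_j=f_{jk},\qquad f_i=f_{ik}+(f_{ij}+f_{jk}+f_{ki})\circ\pi
\end{equation}
satisfy $f_l-f_m=f_{lm}$ on $\Gamma_{lm}$ for all distinct $l,m\in\{i,j,k\}$.

\begin{lemma}\label{lem:zeta}
There are compactly supported vector fields $\zeta_i\in\mathcal F$ with $\zeta_i-\zeta_j=\sigma_{ij}\bar n_{ij}$ on $\Gamma_{ij}$.
\end{lemma}

\begin{proof}
Take a Whitney covering of $\R^d\setminus\Sigma$ by balls $U$ with centers $y_U$ and radii $r_U=c\,d_\Sigma(y_U)$, and a subordinate partition of unity with $|\nabla^k\theta_U|\leq Cr_U^{-k}$. Let $K_U$ be the set of those $i$ for which $\delta_i$ vanishes somewhere in $U$. If $c$ is small, then $|K_U|\leq3$ by \eqref{geom}. Let $a_U(t)$ be the value of $a$ at a point of $\Gamma$ closest to $y_U$. For distinct $i,j\in K_U$, put
\[
f_{ij}=\sigma_{ij}\bar n_{ij}-a_Up_{ij}=(a_{ij}-a_U)p_{ij}.
\]
These fields satisfy \eqref{class}. By H\"older continuity, $|f_{ij}|+|Df_{ij}|\leq Cr_U^\alpha$ on a fixed multiple of $U$.

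If $|K_U|=3$, their cyclic sum vanishes on the edge by \eqref{herring}, and we define $f_i$ by \eqref{potentials}. Here $\pi$ moves points of $U$ by at most $Cr_U$, so for small $c$ it changes $d_\Sigma$ by a bounded factor. If $K_U=\{i,j\}$, we take $f_i=f_{ij}$ and $f_j=0$. All remaining $f_i$ are set to zero.

The fields $\zeta_i^U=a_Up_i+f_i$ have the required differences on the faces in $U$, and they satisfy \eqref{class} uniformly in $U$. On $U\cap U'$,
\[
|\zeta_i^U-\zeta_i^{U'}|+|D(\zeta_i^U-\zeta_i^{U'})|\leq Cr_U^\alpha.
\]
Since $\sum_U\nabla\theta_U=0$ and $\rho\leq Cr_U$, the fields $\zeta_i=\sum_U\theta_U\zeta_i^U$ satisfy \eqref{class} as well. The fields $\zeta_i$ and $D\zeta_i$ extend continuously to $\Sigma$, with values $ap_i$ and $D(ap_i)$. Outside a ball, $p_i=0$ and thus $\zeta_i=0$.
\end{proof}

\subsection{Correction of the length: Proof of Theorem~\ref{thm:calib}}

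\step{Step 1: Definition of $\xi_i$.}
In a flat chart the vectors $p_i$, $i\in J$, are affinely independent. So there is a unique vector $b$ in the span of their differences with
\begin{equation}\label{defb}
b\cdot p_{ij}=-\nabla\cdot(\zeta_i-\zeta_j)-B\cdot(\zeta_i-\zeta_j)
\end{equation}
for all $i,j\in J$. A partition of unity gives a compactly supported field $b$ satisfying \eqref{defb} wherever $\delta_i+\delta_j\leq c_0$, after decreasing $c_0$. By \eqref{reg1} and \eqref{class},
\begin{equation}\label{estb}
|\nabla^kb|+|\nabla^kDb|\leq C\rho^{\alpha-1-k}\qquad(k=0,1).
\end{equation}
Let $\kappa$ be smooth, with $\kappa(s)=s$ for $s\leq1$ and $\kappa$ constant for $s\geq2$. Define
\[
\xi_i=\zeta_i+\hat\delta_i\,b,\qquad\hat\delta_i=\ell\,\kappa\big(\min\{\delta_i,d_\Sigma\}/\ell\big).
\]
Then $\hat\delta_i=\delta_i$ where $\delta_i\leq\rho$. Both $\hat\delta_i$ and $D\hat\delta_i$ are bounded by $C\rho$ and have bounded gradients. Hence $\xi_i$ is continuous up to $t=0$, $D\xi_i$ is continuous for $t>0$, and
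\begin{equation}\label{estxi}
|D\xi_i|\leq C\ell^\alpha,\qquad|\nabla\xi_i|+|\nabla D\xi_i|\leq C\rho^{\alpha-1}.
\end{equation}

\step{Step 2: Proof of \eqref{C3}.}
In $\bar\Omega_j$ we have $\delta_j=0$ and $\nabla_x\delta_i=p_{ij}$. Where $\delta_i<c\rho$, equation \eqref{defb} therefore gives
\[
r_i-r_j=\delta_i(\nabla\cdot b+B\cdot b).
\]
Elsewhere we use $|r_k|+|Dr_k|\leq C\rho^{\alpha-1}$. In both cases, the left-hand side of \eqref{C3} is at most $C\rho^{\alpha-2}\min\{\delta_i,\rho\}\leq C\ell^\beta m_i$.

\step{Step 3: Proof of \eqref{C1} and \eqref{C2}.}
Put $s=\delta_i+\delta_j$, so that $\omega_{ij}$ is comparable to $s^2(\rho+s)^{\beta-2}$. On $\Gamma_{ij}$ we have $\xi_{ij}=\bar n_{ij}$ at all times. Since $\dot p_{ij}=-(\nabla B)^{\Tr}p_{ij}$, it follows that $Z_{ij}=0$ there. Everywhere,
\begin{equation}\label{far}
|Z_{ij}|+\big|D|\xi_{ij}|^2\big|\leq C\ell^\alpha,\qquad|\nabla Z_{ij}|\leq C\rho^{\alpha-1}.
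\end{equation}
Lemma~\ref{lem:incr} and \eqref{geom} now give
\begin{equation}\label{first}
|\xi_{ij}-\bar n_{ij}|+|Z_{ij}|\leq Cs(\rho+s)^{\alpha-1}.
\end{equation}
We claim that also
\begin{equation}\label{second}
\big|1-|\xi_{ij}|^2\big|+\big|D|\xi_{ij}|^2\big|\leq Cs^2(\rho+s)^{\alpha-2}.
\end{equation}
For $s\geq c\rho$, this follows from Lemma~\ref{lem:incr} and \eqref{estxi}. For $s<c\rho$, put $w=\zeta_i-\zeta_j$ and $\lambda_{ij}=\lambda_i-\lambda_j$. Then
\[
\sigma_{ij}^2(|\xi_{ij}|^2-1)=u+\lambda_{ij}v+\lambda_{ij}^2|b|^2,\qquad u=|w|^2-\sigma_{ij}^2,\quad v=2b\cdot w.
\]
On $\Gamma_{ij}\setminus\Sigma$ we have $w=\sigma_{ij}\bar n_{ij}$, and the equation of motion reads $\nabla^{\mathrm{tan}}\cdot w=-B\cdot w$. So \eqref{defb} becomes $b\cdot p_{ij}=-\bar n_{ij}\cdot\partial_{\bar n_{ij}}w$. Consequently,
\[
u=0\quad\text{and}\quad\nabla u+v\nabla\lambda_{ij}=0\qquad\text{on }\Gamma_{ij}\setminus\Sigma.
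\]
This holds at all times, so it also holds with $(Du,Dv)$ in place of $(u,v)$. By \eqref{geom}, the nearest point of $\Gamma_{ij}$ is at distance at most $Cs\leq\rho/2$. Taylor expansion at that point, with \eqref{class} and \eqref{estb}, proves \eqref{second}.

Estimates \eqref{first} and \eqref{second} imply \eqref{C1}, and they imply \eqref{C2} where $s\leq\ell$. Where $s>\ell$, we have $\omega_{ij}\geq c\ell^\beta$, and \eqref{C2} follows from \eqref{far}.

\step{Step 4: Construction of $\tilde\xi_i$.}
By convexity and \eqref{weights}, the conditions \eqref{C4} are preserved under gluing with a finite partition of unity. Outside a large ball we take $\tilde\xi_i=0$. It thus suffices to work near a point $(y_0,t_0)$ with $t_0\in[0,T]$. Let $J=J(y_0)$.

The points $\xi_i(y_0,t_0)$, $i\in J$, have mutual distances $\sigma_{ij}$. After a rigid motion, they agree with the corresponding points $q_i$ from the definition of admissibility. For $i\in J$, choose $v_i\in\R^d$ with $v_i\cdot\bar n_{ij}(y_0,t_0)=2$ for all $j\in J\setminus\{i\}$. Set
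\[
\tilde\xi_i=\xi_i-M\omega_iv_i\quad(i\in J),\qquad\tilde\xi_i=q_i\quad(i\notin J).
\]
For distinct $i,j\in J$ we have $v_i\cdot\xi_{ij}\geq1$ near $(y_0,t_0)$. So by \eqref{C1},
\[
|\tilde\xi_{ij}|^2\leq1+C\omega_{ij}-2M\sigma_{ij}^{-1}\omega_{ij}+CM^2\omega_{ij}^2.
\]
Fix $M$ large. As $\omega_i\leq\delta_i^\beta$, the right-hand side is at most $1-\omega_{ij}$ in a smaller neighborhood. For all other pairs, $|\tilde\xi_{ij}|\leq1-c$ near $(y_0,t_0)$ by continuity.

The last two bounds in \eqref{C4} follow from \eqref{weights} if $i\in J$. If $i\notin J$, they follow from \eqref{estxi}, because then $\omega_i\geq c$ and $m_i\geq c\rho^{\beta-1}$. \qed

\section{The linearized flow on a simplicial cone}\label{sec:linear}

\subsection{Setting and main estimate}
Let $q_i\in\R^d$, $i\in J$, be affinely independent with $|q_i-q_j|=\sigma_{ij}$, where $|J|\geq2$. In this section $\lambda_i(y)=q_i\cdot y$. Thus $\Gamma$ is a cone with constant normals $n_{ij}=(q_i-q_j)/\sigma_{ij}$. Let $N$ be the span of these normals. We call $\Gamma_J=N^\perp$ the \emph{spine}. Here $d_\Sigma$ is the untruncated distance to $\Sigma$, which is infinite if $|J|\leq3$.

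A \emph{cocycle} is a family of functions $u_{ij}=-u_{ji}$ on the faces with
\[
\sigma_{ij}u_{ij}+\sigma_{jk}u_{jk}+\sigma_{ki}u_{ki}=0\quad\text{on each edge }\Gamma_{ijk}.
\]
The normal components $w^\perp=(n_{ij}\cdot w)$ of a vector field $w$ form a cocycle. Our data are pairs $(f,h)$ of functions $f_{ij}=-f_{ji}$ and $h_{ij}=h_{ji}$ on the faces. Such a pair is \emph{null} if $f=0$ and $h_{ij}=h_{jk}=h_{ki}$ on each edge. We wish to solve $L_0w=(f,h)$ up to null data, where
\[
L_0w=\big((\partial_t-\Delta)w^\perp_{ij},\ n_{ij}\cdot(\nabla w)n_{ij}\big)
\]
and $\Delta$ is the Laplacian of the face.

This is a problem for $u=w^\perp$ alone. On an edge, the outer conormals of the faces $ij$, $jk$, $ki$ are $\nu=On$, where $O$ is a quarter turn of the plane normal to the edge. Let $S$ be the trace-free symmetric part of $\nabla w$ in this plane, and let $\equiv$ denote equality of triples up to a common constant. Then
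\[
n\cdot(\nabla w)n\equiv n\cdot Sn,\qquad\partial_\nu u\equiv n\cdot SOn.
\]
The matrix $SO$ is again trace-free and symmetric, and the three normals are pairwise non-parallel. So either triple determines $S$. Hence there is a linear map $\Lambda$ for each edge such that our problem is equivalent to
\begin{equation}\label{lin}
u\text{ is a cocycle},\qquad(\partial_t-\Delta)u=f\text{ on faces},\qquad\partial_\nu u\equiv\Lambda h\text{ on edges}.
\end{equation}
With $\langle u,v\rangle=\sum_{i<j}\sigma_{ij}\int_{\Gamma_{ij}}u_{ij}v_{ij}$, the weak form of \eqref{lin} is
\[
\langle\partial_tu,v\rangle+\langle\nabla u,\nabla v\rangle=\langle f,v\rangle+\sum_{\text{edges}}\ \sum_{\text{cyclic}}\sigma_{ij}\int_{\Gamma_{ijk}}(\Lambda h)_{ij}v_{ij}
\]
for all $H^1$ cocycles $v$ of compact support.

We next define the norms. For $z=(y,t)$, let $Q_r(z)=B_r(y)\times(t-r^2,t]$. Fix a space-time set $G$ and a scale $r$, and put $\rho=\min\{d_\Sigma,r\}$. For a function defined in space or on a face, let
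\[
[f]_{m,\gamma}=\sup_{z\in G}\rho(z)^{-\gamma}\|f\|_{C^{m+1/2}(G\cap Q_{\rho(z)/2}(z))}.
\]
Here points of $\Sigma$ are omitted, and the parabolic H\"older norm is taken after rescaling by $\rho(z)$. Set
\begin{gather*}
|f|_1=[f]_{1,\alpha-1},\qquad|h|_2=r^{-\alpha}\sup|h|+|\nabla h|_1+[\partial_th]_{0,\alpha-2},\\
|w|_3=r^{-1-\alpha}\sup|w|+|\nabla w|_2+|\partial_tw|_1.
\end{gather*}
We write $|\cdot|_{k;G,r}$ to display the set and the scale. For functions on the time interval $(0,T]$, with $T\leq1$ and $D=t\partial_t$, define
\[
|f|_{k,T}=\sup_{t\leq T}|f|_{k;\,\R^d\times(t/2,t],\,\sqrt t},\qquad\|f\|_k=\sum_{j=0}^2|D^jf|_{k,T}.
\]

Each face and each closed phase is a convex cone. Moving any of its points by $s$ in a fixed interior direction leads to distance at least $cs$ from $\Sigma$. Integration along such paths shows that $|h|_2$ and $|w|_3$ control the parabolic $C^\alpha$ and $C^{1+\alpha}$ seminorms up to $\Sigma$. More precisely, let $l_z$ be the spatial Taylor polynomial of degree one of $w$ at $z$. If $R\leq r$ and $Q_{CR}(z)\subset G$, then
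\begin{equation}\label{taylor}
|h-h(z)|_{2;Q_R(z),R}\leq C|h|_{2;G,r},\qquad|w-l_z|_{3;Q_R(z),R}\leq C|w|_{3;G,r}.
\end{equation}
The same holds if all sets are intersected with a time interval.

\begin{proposition}\label{prop:model}
There is $\alpha_*\in(0,1)$ such that the following holds for $0<\alpha<\alpha_*$. To data $(f,h)$ of bounded support one can linearly assign a vector field $w$ such that $L_0w-(f,h)$ is null and
\[
\|w\|_3\leq C(\|f\|_1+\|h\|_2).
\]
The constant depends neither on $T$ nor on the support.
\end{proposition}

The next two lemmas are proved by induction on $|J|$, based on the following observation. If $y$ has distance $R$ from the spine, then $\delta_i(y)\geq cR$ for some $i$. So on a ball $B_{cR}(y)$, the cone agrees with the cone of $J\setminus\{i\}$.

\subsection{Local Schauder estimates}

\begin{lemma}\label{lem:schauder}
There is $\alpha_*\in(0,1)$ such that for $0<\alpha<\alpha_*$, every weak solution of \eqref{lin} in a cylinder $Q_r$ with arbitrary center satisfies
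\[
|u|_{3;Q_{r/2},r}\leq C\Big(r^{-1-\alpha}\Big(r^{-d-1}\iint_{Q_r}u^2\Big)^{1/2}+|f|_{1;Q_r,r}+|h|_{2;Q_r,r}\Big).
\]
\end{lemma}

\begin{proof}
We may assume that $r=1$ and that the bracket on the right is at most one.

\step{Step 1: At most three phases.}
If $|J|=3$, identify the three faces with one half-space. Then $\sigma_{ij}u_{ij}+\sigma_{jk}u_{jk}+\sigma_{ki}u_{ki}$ solves a heat equation with zero Dirichlet data, and the differences $u_{ij}-u_{jk}$ solve Neumann problems. The classical local Schauder estimate \cite[Chapter~IV]{LSU} bounds the $C^{3+1/2}$ norm of such a solution on $Q_{1/2}$ by its $L^2$ norm, the $C^{1+1/2}$ norm of the source, and the $C^{2+1/2}$ norm of the Neumann data on $Q_1$. This is the claim. For $|J|=2$, use the interior estimate.

From now on let $k=|J|-1\geq3$, and assume the lemma for fewer phases.

\step{Step 2: Homogeneous solutions of degree at most one are affine.}
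Let $y'$ be the component of $y$ in $N$. The \emph{link} is the intersection of $\Gamma$ with the unit sphere of $N$. The Dirichlet form on cocycles on the link has discrete spectrum. Write its eigenvalues as $\gamma(\gamma+k-3)$ with $\gamma\geq0$. An eigenfunction $\Phi$ gives a stationary solution $u=|y'|^\gamma\Phi$ of \eqref{lin} with zero data. If $\gamma=0$, it is constant on each face. We show that $\gamma\in(0,1)$ is impossible, and that $u$ is linear on each face if $\gamma=1$.

Let $k=3$. The claim for $\gamma=1$ is clear, since the faces in $N$ are planar sectors. The link is a graph with four vertices and six arcs of length less than $\pi$. Let $\gamma>0$, and let $\Theta$ be the derivative of $\Phi_{ij}$ in the direction $y'\times n_{ij}$; compare the study of Jacobi fields on polyhedral cones in \cite{CES}. The edge condition says that $\Theta$ is continuous at the vertices. The cocycle condition says that its outgoing derivatives, weighted by $\sigma_{ij}$, sum to zero. So $\gamma^2$ is an eigenvalue of the weighted Kirchhoff Laplacian of the graph.

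Functions vanishing at the four vertices have Rayleigh quotient greater than one. By the min-max principle, this Laplacian therefore has at most four eigenvalues in $[0,1]$. The constants and the three coordinate functions provide the eigenvalues $0,1,1,1$. Hence $\gamma\notin(0,1)$.

Let $k\geq4$. By induction, locally away from the spine, $u$ is $C^3$ on each face outside $\Sigma$, with $|\nabla u|\leq C$ and $|\nabla^2u|\leq Cd_\Sigma^{\alpha-1}$. On the faces, $\Delta|\nabla u|^2=2|\nabla^2u|^2$. On an edge, with $\nabla_e$ and $\Delta_e$ taken along the edge,
\[
\tfrac12\partial_\nu|\nabla u|^2=\nabla_eu\cdot\nabla_e\partial_\nu u-\partial_\nu u\,\Delta_eu.
\]
The weighted sum of these three fluxes vanishes, since $u$ is a cocycle and $\partial_\nu u$ is the same on the three faces. Now integrate against a radial test function in $N\setminus\{0\}$. Cutting off at distance $\epsilon$ from $\Sigma$ causes an error $O(\epsilon^\alpha)$. By homogeneity we obtain, with weighted integrals over the link,
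\[
(\gamma-1)(2\gamma+k-5)\int|\nabla u|^2=\int|\nabla^2u|^2\geq(\gamma-1)^2\int|\nabla u|^2.
\]
The inequality comes from the radial derivative of $\nabla u$. For $\gamma\in(0,1)$ it would give $\gamma\leq4-k\leq0$, which is absurd. For $\gamma=1$ the identity gives $\nabla^2u=0$.

\step{Step 3: Decay at the spine.}
Consider $\mathcal L=-\Delta+\frac12x\cdot\nabla$, defined by the Dirichlet form on cocycles with the weight $e^{-|x|^2/4}$. Separation of variables, with Laguerre polynomials in $|x'|^2$ and Hermite polynomials along the spine, gives the eigenvalues $\frac12(\gamma+2m+m')$ with $m,m'\in\mathbb N_0$. By Step~2, the eigenvalues in $[0,\frac12]$ are $0$ and $\frac12$. Their eigenfunctions are the affine solutions homogeneous of degree $0$ and $1$, respectively. Decrease $\alpha_*$ so that all other eigenvalues are at least $(1+\alpha_*)/2$.

Let $z^*\in Q_{3/4}$ lie on the spine, and let $R\leq c_1$ with $c_1$ small. We claim that there is an affine stationary solution $l$ with data $(0,h(z^*))$ and with bounded coefficients such that
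\begin{equation}\label{decay}
R^{-d-1}\iint_{Q_{2R}(z^*)}|u-l|^2\leq CR^{2+2\alpha}.
\end{equation}
Translate $z^*$ to the origin. Since the $q_i$ span a simplex, there is a bounded symmetric matrix $M$ with $n_{ij}\cdot Mn_{ij}=h_{ij}(z^*)$ for all $i\neq j$. Subtracting $(My)^\perp$ from $u$, we may assume $h(z^*)=0$.

Let $\theta$ be a cutoff function for $B_{4c_1}$ in $B_{8c_1}$. For $s\in[s_0,s_1]$, where $e^{-s_0}=16c_1^2$ and $e^{-s_1}=R^2$, put
\[
U(x,s)=e^{(1+\alpha)s/2}(\theta u)\big(e^{-s/2}x,\,R^2-e^{-s}\big).
\]
Then, in the weak sense,
\[
\partial_sU+\mathcal LU=\tfrac{1+\alpha}2U+g.
\]
The functional $g$ has three parts. The first is a source bounded by $Cd_\Sigma(x)^{\alpha-1}$, which is square integrable for the Gaussian weight. The second consists of edge data, bounded by $C(1+|x|)^\alpha$ because of \eqref{taylor}. The third consists of the cutoff errors, which are supported in $\{|x|\geq4c_1e^{s/2}\}$. There the Gaussian weight beats every power of $e^s$, while Caccioppoli's inequality bounds $u$ locally in $L^\infty_tL^2\cap L^2_tH^1$.

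With the trace inequality, it follows that $\int\|g\|^2\,ds\leq C$ on every interval of unit length, in the dual norm of the Gaussian $H^1$ space. Also, $U(s_0)$ is bounded in the Gaussian $L^2$ space.

On the orthogonal complement of the first two eigenspaces, $\mathcal L-\frac{1+\alpha}2$ is coercive. So the energy estimate bounds this component of $U$ uniformly in $s$. Each of the finitely many remaining coefficients solves $c'=\kappa c+g_c$, where $\kappa\in\{\frac{1+\alpha}2,\frac\alpha2\}$ and $g_c$ is the corresponding coefficient of $g$. Therefore
\[
\big|c(s)-c(s_1)e^{\kappa(s-s_1)}\big|\leq\int_s^{s_1}e^{\kappa(s-s')}|g_c(s')|\,ds'\leq C.
\]
In the original variables, the terms $c(s_1)e^{\kappa(s-s_1)}$ form a stationary affine solution $l$. Evaluating at $s_0$ bounds the coefficients of $l$. The range $R^2\leq e^{-s}\leq5R^2$ gives \eqref{decay}.

\step{Step 4: Conclusion.}
Let $z\in Q_{1/2}$ have distance $R>0$ from the spine. If $R\geq c_1$, apply the induction hypothesis in a cylinder of fixed size around $z$. Otherwise, let $z^*$ be the projection of $z$ onto the spine, and apply the induction hypothesis to $u-l$ in $Q_{cR}(z)$. The data are $(f,h-h(z^*))$, so \eqref{taylor} and \eqref{decay} give
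\[
|u-l|_{3;Q_{cR/2}(z),cR}\leq C.
\]
Since $d_\Sigma(z)\leq R$ and $l$ is affine with bounded coefficients, these estimates together prove the lemma.
\end{proof}

\subsection{From cocycles to vector fields}

\begin{lemma}\label{lem:ext}
There is a linear operator $\mathsf E$, acting in the space variable only, that maps cocycles to vector fields and satisfies $(\mathsf Eu)^\perp=u$. For every scale $r$ and every time interval $I$,
\[
|\mathsf Eu|_{3;\R^d\times I,r}\leq C|u|_{3;\R^d\times I,r}.
\]
\end{lemma}

\begin{proof}
Suppose that functions $f_i$ satisfy $f_i-f_j=\sigma_{ij}u_{ij}$ on $\Gamma_{ij}$. Then the equations $w\cdot(q_i-q_j)=f_i-f_j$ define a field $w$ with values in $N$ and $w^\perp=u$.

\step{Step 1: At most three phases.}
If $|J|=3$, extend each $\sigma_{ij}u_{ij}$ to its hyperplane by a higher-order reflection, and then constantly in the normal direction. Now apply \eqref{potentials}. These operations commute with dilations and are bounded on parabolic H\"older spaces. If $|J|=2$, only the constant extension is needed.

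\step{Step 2: Affine cocycles.}
Let $|J|\geq4$, and let $\mathcal A$ be the space of divergence-free affine fields with values in $N$. We claim that $l\mapsto l^\perp$ maps $\mathcal A$ bijectively onto the affine cocycles.

On the spine all cocycle conditions hold, so affine functions $f_i$ as above exist there. It remains to consider cocycles that are linear in $y'$. On each ray $\Gamma_{J\setminus\{m\}}\cap N$, the cocycle conditions provide linear functions $f_i$, $i\neq m$. For fixed $i$, the rays with $m\neq i$ form a basis of $N$, so $f_i$ extends linearly to $N$. The cone $\Gamma_{ij}\cap N$ is spanned by the rays with $m\neq i,j$. Hence $f_i-f_j=\sigma_{ij}u_{ij}$ on it.

An affine field with values in $N$ and zero normal components vanishes on the spine and has every ray as an eigendirection. It is therefore a multiple of $y'$. This proves the claim.

\step{Step 3: Induction.}
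Take a Whitney covering of the complement of the spine by balls $U$ of radius $cR_U$, where $R_U$ is the distance from the center to the spine. Let $\theta_U$ be a subordinate partition of unity, and let $\tilde\theta_U$ be a cutoff function for $U$ in $2U$. On $4U$ the cone agrees with a cone having one phase fewer. Let $\mathsf E_U$ be the operator for that cone.

Let $y_U^*$ be the projection of the center onto the spine. Let $\Pi_Uu\in\mathcal A$ be the field whose normal components are closest to $u$ in $L^2$ on $\Gamma\cap B_{R_U}(y_U^*)\cap\{d_\Sigma>cR_U\}$. Define
\[
\mathsf Eu=\sum_U\Big(\theta_U\Pi_Uu+\tilde\theta_U\,\mathsf E_U\big[\theta_U\big(u-(\Pi_Uu)^\perp\big)\big]\Big).
\]
Then $(\mathsf Eu)^\perp=u$, and $\mathsf El^\perp=l$ for $l\in\mathcal A$.

Normalize $|u|_3\leq1$, and consider a point $z$ at distance $R$ from the spine. Near $z$ only boundedly many terms contribute, and their $R_U$ are comparable to $R$. Suppose first that $R\geq r$. Then $\Pi_Uu$ depends only on values of $u$ at points where $\rho\geq cr$, so $|\Pi_Uu|_3\leq C$ on $2U$. The cutoffs are bounded multipliers at scale $r$, and the induction hypothesis gives the bound near $z$.

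If $R<r$, let $z^*$ be the projection of $z$ onto the spine. The Taylor polynomials of $u$ at $z^*$ form an affine cocycle $l^\perp$ with $l\in\mathcal A$. By \eqref{taylor}, $u-l^\perp$ has bounded norm at scale $R$ on $Q_{CR}(z^*)$. The previous case, at scale $R$, bounds $\mathsf Eu-l=\mathsf E(u-l^\perp)$ near $z$. Since $|l|\leq Cr^{1+\alpha}$ and $|\nabla l|\leq Cr^\alpha$ there, the lemma follows.
\end{proof}

\subsection{Solution of the model problem: Proof of Proposition~\ref{prop:model}}
Normalize $|f|_{1,T}+|h|_{2,T}\leq1$. Since $f\in L^2$ and $h$ is bounded, Galerkin's method gives a unique weak solution $u\in L^2_tH^1$ of \eqref{lin} with $u(0)=0$.

Fix $(y_0,t_0)$, put $r=\sqrt{t_0}$ and $\varphi=e^{-|y-y_0|/r}$, and test with $\varphi u$. By the trace inequality,
\[
\frac d{dt}\langle\varphi u,u\rangle\leq Cr^{-2}\langle\varphi u,u\rangle+Cr^2\langle\varphi f,f\rangle+Cr\int_{\text{edges}}\varphi|h|^2.
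\]
We have $|f|\leq Cd_\Sigma^{\alpha-1}+Ct^{(\alpha-1)/2}$ and $|h|\leq Cr^\alpha$ for $t\leq t_0$. Hence $\langle\varphi u,u\rangle\leq Cr^{d+1+2\alpha}$ for these times. Lemma~\ref{lem:schauder} now yields
\begin{equation}\label{apriori}
|u|_{3,T}\leq C\big(|f|_{1,T}+|h|_{2,T}\big).
\end{equation}
This argument does not use the support of the data. It also applies to any weak solution with $u(0)=0$ that is bounded and has bounded gradient.

To estimate $Du$ we dilate time, in the spirit of \cite{Ang}. For $\frac12<\kappa<1$, the function $u^\kappa(t)=u(\kappa t)$ solves \eqref{lin} with data
\[
\big(f^\kappa+(1-\kappa^{-1})\partial_tu^\kappa,\ h^\kappa\big).
\]
Apply \eqref{apriori} to $(u^\kappa-u)/\log\kappa$. The corresponding quotients of $f$ and $h$ are averages of dilates of $Df$ and $Dh$. Letting $\kappa\to1$, we find that $Du$ solves \eqref{lin} with data $(Df+\partial_tu,Dh)$ and satisfies \eqref{apriori} with these data. Repeating the argument bounds $D^2u$.

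Finally, take $w=\mathsf Eu$, and note that $\mathsf E$ commutes with $D$. \qed

\section{Existence of strong solutions: Proof of Theorem~\ref{thm:exist}}\label{sec:exist}

Up to isometries, only finitely many cones occur for given $\sigma$ and $d$. Let $\alpha_*$ be the smallest of their exponents. We use the norms $\|\cdot\|_k$ on $\R^d$ and, through flat charts, on the faces of the reference partition. Let $\mathbb Y$ be the Banach space of data $(f,h)$ with norm $\|f\|_1+\|h\|_2$.

Write $\|g\|_2'$ for the seminorm obtained from $\|g\|_2$ by omitting the term with $\sup|g|$. Since $\rho\leq\sqrt T$, the definitions and Leibniz' rule give, for $k=1,2$,
\begin{gather}
\|gv\|_k\leq C\big(\sup|g|+T^{\alpha/2}\|g\|_2'\big)\|v\|_k\leq CT^{\alpha/2}\|g\|_2\|v\|_k,\label{product}\\
\|w\|_1+\|w\|_2+\|\nabla w\|_1\leq CT^{1/2}\|w\|_3.\label{lower}
\end{gather}
Moreover, boundedness of $\sup|g|+\|g\|_2'$ is preserved under composition with smooth functions.

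\step{Step 1: The equation.}
Let $\psi_0$ be the diffeomorphism describing $\bar\chi_0$, and let $a$ be the associated function on $\Gamma$. Let $A_0\in C^{0,\alpha_0}(\R^d)$ be a bounded extension of $\log a$. Mollify $\psi_0$ and $A_0$ at scale $\sqrt t$ with a radial kernel of compact support, and call the results $\psi^0(\cdot,t)$ and $A^0(\cdot,t)$.

We seek $\psi=\psi^0+w$, where $w$ has bounded support and $\|w\|_3\leq1$. For small $T$, each $\psi_t$ is $C^1$-close to $\psi_0$ and hence a diffeomorphism. Let $F=\nabla\psi$, and use the notation \eqref{pna}. With $M_{ij}=F^{-1}(\Id-\bar n_{ij}\otimes\bar n_{ij})F^{-\Tr}$, define on $\Gamma_{ij}$
\[
\Phi(w)=\Big(\bar n_{ij}\cdot\big(\partial_t\psi-M_{ij}:\nabla^2\psi\big)+\frac{M_{ij}:\nabla^2(\lambda_i-\lambda_j)}{|p_{ij}|},\ \log a_{ij}-A^0\Big).
\]
The chain rule for $(\lambda_i-\lambda_j)\circ\psi_t^{-1}$ shows that the first component is the normal velocity minus the mean curvature. By \eqref{herring2}, condition ii) of Definition~\ref{def:strong} holds exactly when $\Phi(w)$ is null.

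We have $\log a_{ij}=A_0$ on $\Gamma_{ij}$ at time zero. The standard estimates for mollifications therefore give
\begin{equation}\label{residual}
\|\Phi(0)\|_{\mathbb Y}\leq CT^{(\alpha_0-\alpha)/2}.
\end{equation}

\step{Step 2: The linear part.}
With all coefficients evaluated at $\psi^0$, let
\[
Lw=\big(\bar n_{ij}\cdot(\partial_tw-M_{ij}:\nabla^2w),\ \bar n_{ij}\cdot(\nabla w)F^{-1}\bar n_{ij}\big),
\]
and put $\mathcal N(w)=\Phi(w)-\Phi(0)-Lw$. The second component of $L$ is the derivative of $\log a_{ij}$. So the derivative of $\mathcal N$ at $w$ in a direction $v$ consists of terms of the three types
\[
\nabla w\,(\partial_tv,\nabla^2v),\qquad\nabla v\,(\partial_t\psi,\nabla^2\psi,1),\qquad\nabla w\,\nabla v.
\]
The first two types occur in the first component and the third in the second. Their coefficients are smooth functions of $(y,\nabla\psi^0,\nabla w)$. By \eqref{product}, $\mathcal N$ has Lipschitz constant at most $CT^{\alpha/2}$ on $\{\|w\|_3\leq1\}$.

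\step{Step 3: An approximate right inverse.}
Fix $\epsilon>0$. At each $y_0\in\Gamma$, choose smooth coordinates in which the differences $\lambda_i-\lambda_j$, $i,j\in J(y_0)$, are linear and whose differential at $y_0$ is $\nabla\psi_0(y_0)$. In these coordinates, $\Gamma$ is the cone of Section~\ref{sec:linear} with $q_i=a(y_0)p_i(y_0)$, evaluated at time zero. On a small ball around $y_0$, and for small $T$, the leading coefficients of $L$ differ from those of $L_0$ by at most $\epsilon$.

By Besicovitch's theorem, finitely many such balls $U_m$ cover $\Gamma$ with overlap bounded in terms of $d$. Choose smooth functions $\theta_m,\tilde\theta_m$ with values in $[0,1]$ and compact support in $U_m$, such that $\sum_m\theta_m=1$ on $\Gamma$ and $\tilde\theta_m=1$ on the support of $\theta_m$. For $Y\in\mathbb Y$, let $w_m$ be the field that Proposition~\ref{prop:model} assigns to $\theta_mY$ in the $m$-th chart. Put
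\[
\mathsf RY=\sum_m\tilde\theta_mw_m,\qquad\mathsf KY=\sum_m\big(L(\tilde\theta_mw_m)-\tilde\theta_mL_0w_m\big).
\]
Then $L\mathsf RY-Y-\mathsf KY$ is null.

On small balls and for small $T$, the charts distort the norms by a factor depending only on $\psi_0$. Terms containing derivatives of the cutoffs, or second derivatives of the charts, gain a power of $T$ by \eqref{product} and \eqref{lower}. The norms are local and the overlap is bounded. Hence, for $T\leq T_\epsilon$,
\[
\|\mathsf R\|\leq C_1,\qquad\|\mathsf K\|\leq C_1\epsilon+C_\epsilon T^{\alpha/2},
\]
with $C_1$ independent of $\epsilon$ and $T$. Choose first $\epsilon$ and then $T$ so that $\|\mathsf K\|\leq\frac14$.

\step{Step 4: Conclusion.}
By \eqref{residual} and Step~2, for small $T$ the map
\[
Y\mapsto-\Phi(0)-\mathsf KY-\mathcal N(\mathsf RY)
\]
is a contraction of the closed ball of radius $1/C_1$ in $\mathbb Y$. Let $Y$ be its fixed point, and put $w=\mathsf RY$. Then $\Phi(w)$ is null.

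For $j=0,1,2$, the bound $\|w\|_3\leq1$ gives
\[
|\nabla^kD^jw|\leq Ct^{(1+\alpha-k)/2}\quad(k=0,1),\qquad|\nabla^kD^jw|\leq C\rho^{1+\alpha-k}\quad(k=2,3).
\]
The derivatives with $k\leq1$ are continuous across $\Sigma$ by \eqref{taylor}. Together with the estimates for the mollification $\psi^0$, this proves \eqref{reg1} and \eqref{reg2} with $\tau=0$. It also shows that $\psi_t\to\psi_0$ in $C^1$ as $t\to0$. Thus $\psi$ defines a strong solution with initial datum $\bar\chi_0$. \qed

\end{document}
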